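# Gradient regularity for sign-changing solutions of Trudinger's equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every weak solution of $\partial_t(|u|^{p-2}u)=\Delta_pu$, $1<p<\infty$, has a locally Hölder continuous spatial gradient. No sign condition is imposed. The estimate also holds for Hölder continuous coefficients, and up to the boundary of $C^{1,\nu}$ domains under homogeneous Dirichlet or Neumann conditions. The main new tool is a maximum principle for $u_+(x,t)u_-(y,t)/|x-y|^2$, which plays the role of the Alt–Caffarelli–Friedman monotonicity formula.

## 1. Introduction

Let $1<p<\infty$ and $\beta(u)=|u|^{p-2}u$. Trudinger's equation is
$$\partial_t\beta(u)=\operatorname{div}(|Du|^{p-2}Du).\tag{1}$$

### Previous results

Trudinger [Tr] proved a Harnack inequality for (1); see also [KK]. Hölder continuity was proved for nonnegative solutions, with general measures, by Kuusi, Siljander and Urbano [KSU] and in [KLSU]. Bögelein, Duzaar and Liao [BDL] proved it for solutions of arbitrary sign.

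The natural next question is whether the $C^{1,\alpha}$ theorem of DiBenedetto and Friedman [DF] for $u_t=\Delta_pu$ holds for (1). Lindqvist, Parviainen and Siltakoski [LPS] proved that strictly positive solutions are Lipschitz in space. The best result to date is due to Bögelein, Duzaar, Gianazza, Liao and Scheven [BDGLS2]: interior Lipschitz and gradient Hölder estimates for **nonnegative** solutions.

The sign condition is essential to that proof. A nonnegative solution vanishes identically up to some time and is positive afterwards. The key bound in [BDGLS2] is $|Du|\lesssim u^{1-1/k}$ for large $k$, which fails already for $u=x_1$. A general solution has a moving nodal set, on which the coefficient $|u|^{p-2}$ of $u_t$ is zero or infinite. For such solutions, higher integrability of $Du$ is known in a range of $p$ [BDKS]. To my knowledge, even local boundedness of $Du$ was open for $p\ne2$.

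### New results

We work in $\mathbb R^n$ with $n\ge2$; the case $n=1$ follows by adding a variable. Put $Q_r=B_r\times(-r^p,0]$. Hölder norms refer to the metric $|x-y|+|t-t'|^{1/p}$. We treat the more general equation
$$\partial_t\beta(u)=\operatorname{div}A_g(Du),\qquad A_g(\xi)=\langle g\xi,\xi\rangle^{\frac{p-2}2}g\xi .\tag{2}$$
Here $g(x,t)$ is a symmetric matrix with $\Lambda^{-1}I\le g\le\Lambda I$ and $[g]\le\Lambda$, where $[g]$ is the $C^\nu$ seminorm and $0<\nu<1$. The *data* are $n,p,\nu,\Lambda$.

Weak solutions are taken in $C_tL^p_{\rm loc}\cap L^p_{\rm loc}W^{1,p}_{\rm loc}$. They are locally bounded and have a continuous representative [BDL], which we always use.

**Theorem 1.** *There are $\alpha\in(0,1)$ and $C$, depending only on the data, such that every weak solution of (2) in $Q_1$, of arbitrary sign, satisfies*
$$\|Du\|_{C^\alpha(Q_{1/2})}\le C\sup_{Q_1}|u| .$$

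**Theorem 2.** *Let $\Omega$ be a bounded $C^{1,\nu}$ domain. Let $u\in C((0,T];L^p(\Omega))\cap L^p_{\rm loc}((0,T];W^{1,p}(\Omega))$ solve (1) weakly, with homogeneous Dirichlet or homogeneous Neumann conditions. Then for $0<\tau<T$,*
$$\|Du\|_{C^\alpha(\overline\Omega\times[\tau,T])}\le C\sup_{\Omega\times(\tau/2,T]}|u|<\infty,$$
*where $\alpha=\alpha(p,\Omega)>0$ and $C=C(p,\Omega,\tau)$.*

Theorem 2 appears to be new even for nonnegative solutions.

**Theorem 3.** *There is $\alpha(n,p)>0$ such that every solution of (1) in $\mathbb R^n\times(-\infty,0]$ with $\sup_{Q_R}|u|=o(R^{1+\alpha})$ as $R\to\infty$ has the form $b+\xi\cdot x$.*

For $p<2$, the exponent in Theorem 1 cannot exceed $p-1$. Indeed, if $\beta(f')=1+\beta(f)$ and $f(0)=0$, then $f(x_1+t)$ solves (1) near the origin, and $f'(s)=1+\beta(s)/(p-1)+o(|s|^{p-1})$.

### Method

The usual doubling of variables compares $u(x,t)$ with $u(y,t)$. Across the nodal set, the diffusion speeds $(|Du|/|u|)^{p-2}$ at the two points can be very different. We maximize the *product* of the two phases instead. At a maximum, the first-order conditions force the two speeds to agree. This gives the following estimate.

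**Theorem 4.** *If $u$ solves (1) in $Q_1$ and $|u|\le1$, then*
$$u_+(x,t)\,u_-(y,t)\le C(n,p)\,|x-y|^2\qquad\text{for }(x,t),(y,t)\in Q_{1/2}.$$

Section 3 proves this and identifies the extremal solutions. Section 4 shows that solutions close to a nonzero linear function are $C^{1,\alpha}$. Section 5 combines the two into a Liouville theorem and deduces Theorem 1 by blow-up.

We use several classical ideas: two-point maximum principles [IL, AC], reflection coupling [LR], De Giorgi's improvement of flatness, and the derivation of Schauder estimates from Liouville theorems [Si]. The product of the phases is suggested by [ACF]. For positive solutions of doubly nonlinear equations, other multi-point arguments appear in [LPS, AHS].

## 2. Preliminaries

Constants $C,c>0$ depend only on the data unless indicated. *Affine* functions depend on $x$ only. A *cutoff* is a smooth function with values in $[0,1]$ that vanishes near the parabolic boundary.

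If $u$ solves (2) and $\lambda\in\mathbb R$, then $\lambda u(rx,r^pt)$ solves (2) with coefficient $g(rx,r^pt)$, whose seminorm is at most $r^\nu[g]$.

We use the following known results.

**(H) Hölder estimate** [BDL, Theorem 1.1]. There is $\alpha_0\in(0,1)$ such that solutions of (2) in $Q_1$ satisfy $\|u\|_{C^{\alpha_0}(Q_r)}\le C_r\sup_{Q_1}|u|$ for $r<1$.

**(P) Strong minimum principle** ([Tr, KK]; see also [BDGLS2, §2]). A nonnegative solution of (1) in $\mathbb R^n\times(t_0,t_1]$ that vanishes at some point at time $t_1$ vanishes identically.

**(S) Schauder estimate** ([St, Theorem 4.1]; see [BDGLS1] for scalar coefficients). Suppose that
$$|\mathcal A|+|\xi||D_\xi\mathcal A|\le C_1|\xi|^{p-1},\qquad D_\xi\mathcal A\ge C_1^{-1}|\xi|^{p-2}I,$$
$$|\mathcal A(x,t,\xi)-\mathcal A(y,t,\xi)|\le C_1|x-y|^{\nu_1}|\xi|^{p-1}.$$
If $v_t=\operatorname{div}\mathcal A(x,t,Dv)$ weakly in $Q_1$ and $|v|\le C_1$, then $Dv$ is bounded and Hölder continuous in $Q_{1/2}$. The norm and the exponent depend only on $n,p,C_1,\nu_1$.

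**(B) Bony's maximum principle** [Bo, §3]. Let $X_1,\dots,X_n,Y$ be smooth vector fields on an open subset of a Euclidean space. Let $W\le0$ be smooth with $(\sum X_i^2+Y)W\ge0$. Then every integral curve of an $X_i$ that meets $\{W=0\}$ stays in this set.

**(E) Energy inequality** (the standard chain rule; see [AL] or [BDL, §3]). If $u$ solves (2), $\ell$ is affine, $\zeta$ is a cutoff, and $T$ is Lipschitz and nondecreasing with $T(0)=0$, then
$$\iint A_g(Du)\cdot D\big(T(u-\ell)\zeta\big)\le\iint\zeta_t\int_\ell^u\beta'(\sigma)T(\sigma-\ell)\,d\sigma .$$

We measure spatial regularity by
$$E(u,r)=\inf_{\ell\text{ affine}}\ \sup_{B_r}|u(\cdot,0)-\ell| .$$

**Lemma 2.1.** *There is $\alpha_1>0$ with the following property. If $u$ solves (2) in $Q_1$, $|u|\le1$ and $|u(0,0)|\ge\kappa>0$, then $\|Du\|_{C^{\alpha_1}(Q_\rho)}\le C_\kappa$ for some $\rho=\rho(\kappa)>0$. In particular, $E(u,r)\le C_\kappa r^{1+\alpha_1}$ for $r\le1$.*

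*A solution of (1) is $C^\infty$ near each interior point where $u\neq0$ and $Du\ne0$.*

*Proof.* By (H), $\tilde u=u/u(0,0)$ takes values in $[\frac12,\frac32]$ on some $Q_{4\rho}$. There $v=\tilde u^{p-1}$ solves
$$v_t=\operatorname{div}A_g\big(\tfrac1{p-1}\tilde u^{2-p}Dv\big).$$
After rescaling $Q_{2\rho}$ to $Q_1$, (H) shows that (S) applies with constants independent of $\kappa$.

If $g=I$ and $Du\ne0$, the flux is locally a smooth, uniformly elliptic function of $(v,Dv)$, and $Dv$ is Hölder continuous. Difference quotients and linear Schauder theory give smoothness. ∎

**Lemma 2.2.** *Let $u_j$ be a locally bounded sequence of solutions of (2) with coefficients $g_j$. Along a subsequence, $u_j\to u$ and $g_j\to g$ locally uniformly, $Du_j\to Du$ locally uniformly in $\{u\ne0\}$, and $u$ solves (2).*

*Proof.* The convergences follow from (H), Lemma 2.1 and the Arzelà–Ascoli theorem. By (E) with $\ell=0$ and $T(\sigma)=\sigma$, the gradients are bounded in $L^p_{\rm loc}$. Taking for $T$ the truncation at $\pm\delta$ then gives
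$$\iint_{K\cap\{|u_j|<\delta\}}|Du_j|^p\le C_K\delta$$
for compact $K$. Hence $Du_j\to0=Du$ in $L^p(K\cap\{u=0\})$. So $Du_j\to Du$ locally in measure, and $A_{g_j}(Du_j)\rightharpoonup A_g(Du)$ in $L^{p'}_{\rm loc}$. ∎

## 3. The product of the two phases

In this section $u$ solves (1). For $x\ne y$ put
$$s=\frac{|x-y|}2,\qquad e=\frac{x-y}{|x-y|},\qquad R_e=I-2e\otimes e,\qquad J_u=\frac{u_+(x,t)\,u_-(y,t)}{s^2}.$$
On the set $\{u(x,t)>0>u(y,t)\}$ define
$$V(x,y,t)=\log u(x,t)+\log(-u(y,t)).$$
For functions of $(x,y,t)$, the symbols $D,D^2$ denote derivatives in $(x,y)\in\mathbb R^{2n}$.

Where $u\ne0$ and $Du\ne0$, the function $v=\log|u|$ satisfies
$$v_t=\operatorname{tr}\big(\sigma(Dv)^2D^2v\big)+|Dv|^p .$$
Here $\sigma(\xi)$ is the positive square root of
$$\frac{|\xi|^{p-2}}{p-1}\Big(I+(p-2)\frac{\xi\otimes\xi}{|\xi|^2}\Big).$$
The matrix $\sigma(\xi)$ is smooth and even in $\xi\neq0$. It acts as $|\xi|^{(p-2)/2}$ on $\xi$ and as a scalar on $\xi^\perp$.

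For $P=(\xi,\eta)$ with $\xi,\eta\ne0$, define the $2n\times n$ matrix $\Sigma$ and the operator $\mathcal F$ by
$$\Sigma(e,P)=\begin{pmatrix}\sigma(\xi)\\ \sigma(\eta)R_e\end{pmatrix},\qquad \mathcal F(e,P,X)=\operatorname{tr}(\Sigma^TX\Sigma)+|\xi|^p+|\eta|^p .$$
Then $\mathcal F$ is smooth, nondecreasing in $X$, and satisfies $\mathcal F(e,\lambda P,\lambda^2X)=\lambda^p\mathcal F(e,P,X)$ for $\lambda>0$. Since $D^2V$ is block diagonal,
$$V_t=\mathcal F(e,DV,D^2V)\tag{3}$$
wherever $D_xV$ and $D_yV$ are nonzero.

**Lemma 3.1.** *Let $\phi(s,t)>0$ and $h(x,y,t)$ be smooth, and put $k=s\phi_s/\phi$ and $m=s^2\phi_{ss}/\phi$. Suppose that $V-2\log\phi-h$ has a local maximum, relative to times $t\le\bar t$, at an interior point $(\bar x,\bar y,\bar t)$. Suppose that, at this point and for some $\gamma>0$,*
$$\gamma\le k\le1,\qquad|m|\le1,\qquad s|Dh|\le\gamma/2 .$$
*Then, at this point,*
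$$s^p\Big(\frac{2\phi_t}\phi+h_t\Big)\le2k^{p-2}m+C_\gamma\big(s|Dh|+s^2|D^2h|\big).$$

*Proof.* Let $\Psi=2\log\phi$. Then $sD\Psi=k(e,-e)$. The quadratic form $s^2D^2\Psi$, evaluated at $(a,b)\in\mathbb R^{2n}$, equals
$$\frac{m-k^2}2\big(e\cdot(a-b)\big)^2+\frac k2\big|(a-b)^\perp\big|^2,$$
where $\perp$ denotes projection onto $e^\perp$.

At $P=k(e,-e)$, the matrix $\Sigma$ maps $e$ to $k^{(p-2)/2}(e,-e)$. It maps $e^\perp$ to vectors $(a,a)$, on which the form vanishes. Therefore
$$s^p\mathcal F(e,D\Psi,D^2\Psi)=2k^{p-2}(m-k^2)+2k^p=2k^{p-2}m .\tag{4}$$

By Lemma 2.1, $V$ is $C^1$ in space, so $DV=D\Psi+Dh$ at the maximum. Both components of this vector are nonzero, so $V$ is smooth nearby. Thus $V_t\ge\Psi_t+h_t$ and $D^2V\le D^2\Psi+D^2h$ at the maximum. By (3),
$$s^p(\Psi_t+h_t)\le\mathcal F\big(e,\;k(e,-e)+sDh,\;s^2D^2\Psi+s^2D^2h\big).$$
The second argument stays in a compact set on which $\Sigma$ is smooth. Also $s^2D^2\Psi$ is bounded, and $\mathcal F$ is affine in $X$. Comparing with (4) proves the lemma. ∎

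**Proof of Theorem 4.** Let $\gamma=\alpha_0/2$, $\varepsilon>0$, and
$$\phi(s)=s-\tfrac13s^{3/2}+\varepsilon s^\gamma\qquad(0<s\le1).$$
Direct computation gives
$$\phi\ge\tfrac23s,\qquad\gamma\le k\le1,\qquad-1\le m\le-\gamma(1-\gamma)s^{1/2}.$$
Take a cutoff $\zeta$ for $Q_{3/4}$ that equals $1$ on $Q_{1/2}$, and put $\chi=\zeta(x,t)\zeta(y,t)$. Fix $T<0$ and consider
$$Z=\chi^4\,u_+(x,t)u_-(y,t)/\phi(s)^2\qquad\text{for }t\le T.$$
By (H), $u_+(x,t)u_-(y,t)\le Cs^{2\alpha_0}$ where $\chi\ne0$. So $Z$ extends continuously by zero to the diagonal and attains its maximum $K^4$.

Suppose $K>0$. At the maximum point, $\chi\ge K(2s/3)^{1/2}$. Since $p>1$, the function $h=-4\log\chi$ satisfies there
$$s|Dh|+s^p|h_t|\le Cs^{1/2}/K,\qquad s^2|D^2h|\le Cs/K^2 .$$
If $K$ is large, Lemma 3.1 applies and gives $cs^{1/2}\le Cs^{1/2}/K$. Hence $K\le C$, independently of $\varepsilon$ and $T$. Let $\varepsilon\to0$ and $T\to0$. ∎

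The next lemma is a weighted maximum principle for $J_u$. Fix $t_0<0$, and put $\tau=t-t_0$ and $\varrho=(1+|x|^2+|y|^2)^{1/2}$. Define
$$G=2(p+1)\log\varrho-2\log\big[(s^p+\tau)(1+\sqrt s)\big]+N\tau .\tag{5}$$
On the diagonal, this function is infinite for $t=t_0$ and finite for $t>t_0$.

**Lemma 3.2.** *There are $N,\delta_0>0$, depending only on $n,p$, with the following property. If $u$ solves (1) in $\mathbb R^n\times(-\infty,0]$, $J_u\le1$, and $0<\delta\le\delta_0$, then*
$$J_ue^{-\delta G}\le\sup_{\{t=t_0\}}J_ue^{-\delta G}\qquad\text{for }t_0\le t<0 .$$

*Proof.* Let $0<\varepsilon\le\delta/4$, $t_0<T<0$, and $Z=s^{2\varepsilon}J_ue^{-\delta G}$ for $t\in[t_0,T]$. Since $s\le\varrho$,
$$Z\le C(t_0)\,s^{2\varepsilon}\varrho^{-\delta}\le C(t_0)\,\varrho^{-\delta/2}.\tag{6}$$
So $Z$ tends to zero at the diagonal and at infinity, and attains its maximum.

Suppose that the maximum is positive and is attained with $\tau>0$. We have $\log Z=V-2\log\phi-h$, where
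$$\phi=s^{1-\varepsilon}\big[(s^p+\tau)(1+\sqrt s)\big]^{-\delta},\qquad h=\delta\big(2(p+1)\log\varrho+N\tau\big).$$
Put $\vartheta_1=s^p/(s^p+\tau)$ and $\vartheta_2=\sqrt s/(1+\sqrt s)$. Then
$$k=1-\varepsilon-\delta\big(p\vartheta_1+\tfrac12\vartheta_2\big),\qquad-C\delta\le sk_s\le0,\qquad m=sk_s-k(1-k).$$
Moreover,
$$s^p\phi_t/\phi=-\delta\vartheta_1,\qquad s|Dh|+s^2|D^2h|\le C\delta\min(s,1).$$
For small $\delta_0$, Lemma 3.1 applies with $\gamma=\frac12$, and $k^{p-1}\ge1/p$. The latter gives
$$2k^{p-2}m\le-2k^{p-1}(1-k)\le-2\delta\vartheta_1-\delta\vartheta_2/p .$$
The terms containing $\vartheta_1$ cancel, and Lemma 3.1 yields
$$Ns^p+\frac1p\,\frac{\sqrt s}{1+\sqrt s}\le C\min(s,1),$$
with $C$ independent of $N$. This is false for $s\le s_1(n,p)$ because of the second term. It is false for $s\ge s_1$ once $N$ is large.

So the maximum of $Z$ is attained at $t=t_0$. Let $\varepsilon\to0$, using (6) to control large $\varrho$ uniformly in $\varepsilon$. Then let $T\to0$. ∎

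**Lemma 3.3 (rigidity).** *Let $U$ solve (1) in $\mathbb R^n\times(-\infty,0]$ with $J_U\le1$. Suppose that $J_U(x_0,y_0,t_0)=1$ for some $x_0\ne y_0$ and $t_0<0$. Then, after a rigid motion of $\mathbb R^n$,*
$$U(x,t_0)=\lambda\,(x_n)_+-\lambda^{-1}(x_n)_-\qquad\text{for some }\lambda>0 .$$

*Proof.* Let $\Psi=2\log s$ and $W=V-\Psi=\log J_U\le0$. Let $\mathcal C=\{W=0,\ t<0\}$. On $\mathcal C$ we have $DV=D\Psi=(e,-e)/s$. By Lemma 2.1, $W$ is smooth in an open neighborhood $\mathcal O$ of $\mathcal C$, and we may assume $s|DW|<\frac12$ there.

By (4) with $\phi=s$, we have $\mathcal F(e,D\Psi,D^2\Psi)=0$. Write $\Sigma=\Sigma(e,DV)$. Then (3) gives, in $\mathcal O$,
$$W_t-\operatorname{tr}(\Sigma^TD^2W\,\Sigma)=\mathcal F(e,D\Psi+DW,D^2\Psi)-\mathcal F(e,D\Psi,D^2\Psi)=b\cdot DW$$
with $b$ smooth. Thus $(\sum X_i^2+Y)W=0$, where $X_1,\dots,X_n$ are the columns of $\Sigma$ and $Y$ is a smooth vector field in $(x,y,t)$. By (B), the flows of the $X_i$ preserve $\mathcal C$. They also fix $t$.

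On $\mathcal C$ we have $X_i=(a_i,R_ea_i)$ with $a_i=\sigma(e/s)e_i$, because $\sigma(e/s)$ commutes with $R_e$. The vector $a_i-R_ea_i$ is parallel to $e$, and $a_i+R_ea_i$ is orthogonal to $e$. So, on $\mathcal C$, the flows preserve $e$ and $e\cdot(x+y)$. Hence they preserve the hyperplane bisecting $x$ and $y$.

Choose coordinates in which this hyperplane, for $(x_0,y_0)$, is $\{x_n=0\}$, with $x_0$ in $H=\{x_n>0\}$. Let $x^*$ be the mirror image of $x$, and put
$$S=\{x\in H:\ J_U(x,x^*,t_0)=1\}.$$
This set is nonempty and closed in $H$. It is also open. Indeed, start at $(x,x^*)$ with $x\in S$, and follow $X_1,\dots,X_n$ in turn for short times. The first component of the endpoint lies in $S$. As a function of the $n$ times, it has the invertible differential $\sigma(e/s)$ at zero.

Therefore $S=H$. The identity $DV=(e,-e)/s$ now says that $D\log|U(\cdot,t_0)|=e_n/x_n$ in both half-spaces. So $U(\cdot,t_0)$ is a positive multiple of $x_n$ in each of them. Since $J_U(x,x^*,t_0)=1$, the two factors have product $1$. ∎

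## 4. Solutions close to a linear function

Put $b=\min(1,p-1)$ and $\mu=\frac12\min(\nu,p-1)$, so that $\mu<b$. Write $x=(x',x_n)$ and
$$\|f\|_r=\Big(\frac1{|Q_r|}\iint_{Q_r}f^2\Big)^{1/2}.$$
For a cutoff $\zeta$ and $l\ge1$, the fundamental theorem of calculus gives, on almost every line parallel to $e_n$,
$$\sup_{x_n}f^2\zeta^l\le\int\big(2|f||Df|\zeta^l+lf^2|D\zeta|\big)\,dx_n .\tag{7}$$

We first treat the linearized equation.

**Lemma 4.1.** *Let $\rho=|x_n|^{p-2}$, and let $a$ be a constant, symmetric, positive definite matrix. Suppose that $w$ and $Dw$ have $L^2(Q_{3/4})$ norms at most $1$, and that $\partial_t(\rho w)=\operatorname{div}(aDw)$ in distributions. Then there is an affine $\ell$ with*
$$|w-\ell|\le Cr^{1+b}\quad\text{in }Q_r,\qquad r\le\tfrac14 .$$
*Here $C$ depends only on $n$, $p$ and the ellipticity bounds of $a$.*

*Proof.* Call derivatives in $(x',t)$ *tangential*. Mollify $w$ in these variables, with a kernel that uses only earlier times. Then all tangential derivatives of $w$ solve the same equation and have finite energy in $Q_{2/3}$. The estimates below are uniform in the mollification.

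Let $\frac12\le r<R\le\frac23$ and $\eta=R-r$. Let $\zeta$ be a cutoff for $Q_R$ that equals $1$ on $Q_r$, with $|D\zeta|+|\zeta_t|\le C/\eta$. Test with $w\zeta^2$. Since $\rho$ is integrable in $x_n$, we can estimate $\iint\rho w^2\zeta$ by (7). Young's inequality gives
$$\iint|Dw|^2\zeta^2\le C\eta^{-2}\iint_{Q_R}w^2 .\tag{8}$$
Let $v=w_t$. Testing with $v\zeta^2$ gives
$$\iint\rho v^2\zeta^2\le C\eta^{-1}\iint_{Q_R}\big(|Dw|^2+|Dw||v|\big).\tag{9}$$

For $f\in H_0^1(-1,1)$ and $0<\delta<1$,
$$\int f^2\le2\delta^{-p}\int\rho f^2+16\delta^2\int f'^2 .$$
This follows from $\rho\ge\delta^p$ for $\delta\le|x_n|\le1$, together with $\sup f^2\le2\|f\|_{L^2}\|f'\|_{L^2}$. Apply it to $f=v\zeta$, with $\delta$ a small multiple of $\eta$. By (9), and by (8) for $v$,
$$\iint_{Q_r}v^2\le\frac12\iint_{Q_R}v^2+C\eta^{-2p-2}\iint_{Q_R}|Dw|^2 .$$
The standard iteration lemma [Gi, Lemma 6.1] removes the first term on the right.

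This bound and (8) show inductively that every tangential derivative $\tilde w$ of $w$ has $\tilde w$ and $D\tilde w$ bounded in $L^2(Q_{1/2})$. Restrict to the product set $\{|x'|<\frac14,\ |x_n|<\frac14,\ -4^{-p}<t\le0\}$. By Sobolev embedding in $(x',t)$, every $\tilde w$ is bounded in $H^1(dx_n)$, uniformly in $(x',t)$. In particular, it is bounded. The equation
$$a_{nn}\tilde w_{nn}=\rho\,\tilde w_t-\sum_{(i,j)\ne(n,n)}a_{ij}\tilde w_{ij}$$
then bounds $\tilde w_{nn}$ in $L^1(dx_n)$. So every $\tilde w_n$ is bounded. Using the equation once more gives $|w_{nn}|\le C(1+\rho)$.

Thus $w_t$ is bounded, and $Dw$ is Lipschitz in $(x',t)$ and $C^{0,b}$ in $x_n$. Since $p\ge1+b$, we may take $\ell=w(0,0)+Dw(0,0)\cdot x$. ∎

**Lemma 4.2.** *There are $\theta\in(0,\frac14)$ and $\varepsilon_1>0$ with the following property. Let $u$ solve (2) in $Q_1$ with $u(0,0)=0$ and $|u|\le3$. Let $\ell$ be affine with $\frac12\le|D\ell|\le2$. Suppose that*
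$$\|u-\ell\|_1\le\varepsilon,\qquad[g]\le\varepsilon^2,\qquad0<\varepsilon\le\varepsilon_1 .$$
*Then $|u|\le3\theta$ in $Q_\theta$, and $\|u-\ell'\|_\theta\le\varepsilon\theta^{1+\mu}$ for some affine $\ell'$.*

*Proof. Step 1: energy estimate.* Rotate so that $\xi=D\ell=\lambda e_n$ with $\lambda>0$. Put $f=u-\ell$, so that $|f|\le C$. Define
$$F=A_g(Du)-A_g(\xi),\qquad F^0=A_g(\xi)-A_{g(0,0)}(\xi),$$
$$\Phi=(1+|Df|)^{p-2}|Df|^2,\qquad\omega=1+|\ell|^{p-2},\qquad q=\max(p,p')\ge2 .$$
Then
$$\partial_t\big(\beta(u)-\beta(\ell)\big)=\operatorname{div}(F+F^0).\tag{10}$$
Since $|Du|+|\xi|$ is comparable to $1+|Df|$, the usual inequalities for $p$-growth fields give
$$F\cdot Df\ge c\Phi,\qquad|F|\le C(1+|Df|)^{p-2}|Df|,\qquad|F^0|\le C\varepsilon^2 .$$
Considering $|Df|\le1$ and $|Df|>1$ separately, we obtain
$$|Df|+|F|\le C\big(\Phi^{1/2}+\Phi^{1-1/q}\big).\tag{11}$$
Also $|\beta(u)-\beta(\ell)|\le C\omega|f|$. The weight $\omega$ depends only on $x_n$, and $\int_{-\delta}^\delta\omega\,dx_n\le C\delta^b$ for $\delta\le1$.

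Let $\zeta$ be a cutoff for $Q_1$ that equals $1$ on $Q_{3/4}$. Put
$$\mathcal N=\iint\sup_{x_n}\big(f^2\zeta^{q-1}\big)\,dx'\,dt .$$
By (E),
$$\iint(F+F^0)\cdot D(f\zeta^q)\le C\iint\omega f^2\zeta^{q-1}\le C\mathcal N .$$
Estimating $\mathcal N$ by (7), we find
$$\iint\Phi\zeta^q+\mathcal N\le C\iint(|f|+\varepsilon)\big(|Df|+|F|\big)\zeta^{q-1}+C\varepsilon^2 .$$
Now use (11), Young's inequality, and $(|f|+\varepsilon)^q\le C(|f|+\varepsilon)^2$. This gives
$$\iint\Phi\zeta^q+\mathcal N\le C\varepsilon^2 .\tag{12}$$

*Step 2: compactness.* Take any sequence $u_j,\ell_j,g_j$ as in the statement, with $\varepsilon_j\to0$. Put $w_j=f_j/\varepsilon_j$. We pass to subsequences freely.

By Lemma 2.2, $u_j$ and $\ell_j$ converge locally uniformly to the same affine function. Since $u_j(0,0)=0$, the limit is $\lambda x_n$ with $\frac12\le\lambda\le2$. Also, $g_j$ tends to a constant matrix $g_\infty$, and $Df_j\to0$ uniformly on each set
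$$D_\delta=Q_{3/4}\cap\{|x_n|>\delta\}.$$

We claim that $w_j$ converges in $L^2(Q_{3/4})$. Write $\beta(u_j)-\beta(\ell_j)=\rho_jf_j$, where $\rho_j=\int_0^1\beta'(\ell_j+\sigma f_j)\,d\sigma$. On $D_\delta$, the functions $\rho_j$ converge uniformly to $\beta'(\lambda x_n)$ and have bounded spatial gradients. By (12) and (10), $\rho_jw_j$ is bounded in $L^2_tH^1_x$ on $D_\delta$, and its time derivative is bounded in $L^2_tH^{-1}_x$. The Aubin–Lions lemma gives $w_j\to w$ in $L^2(D_\delta)$ for every $\delta$. On the remaining strip, the bound for $\mathcal N$ gives
$$\iint_{Q_{3/4}\setminus D_\delta}\omega_j(1+w_j^2)\le C\delta^b .$$
Hence $w_j\to w$ in $L^2(Q_{3/4})$, and $\rho_jw_j\to\beta'(\lambda x_n)w$ in $L^1(Q_{3/4})$.

Next we pass to the limit in the flux. On $Q_{3/4}\cap\{|Df_j|\le1\}$, both $Dw_j$ and $F_j/\varepsilon_j$ are bounded in $L^2$ by (12). On the rest of $Q_{3/4}$ we have $|Df_j|+|F_j|\le C\Phi_j$, so their $L^1$ norms there are at most $C\varepsilon_j$. Thus they converge weakly in $L^1$ to functions $Dw$ and $\bar F$ with $L^2$ norms at most $C$.

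On $D_\delta$ we have $F_j/\varepsilon_j=(a+o(1))Dw_j$, where $a=DA_{g_\infty}(\lambda e_n)$ is symmetric and uniformly positive definite. So $\bar F=aDw$ almost everywhere. Dividing (10) by $\varepsilon_j$ and passing to the limit yields
$$\partial_t\big(\beta'(\lambda x_n)w\big)=\operatorname{div}(aDw)\qquad\text{in all of }Q_{3/4}.$$

*Step 3: conclusion.* By Lemma 4.1, there is an affine $\ell_\infty$ with $\|w-\ell_\infty\|_r\le C_*r^{1+b}$ for $r\le\frac14$. The constant $C_*$ depends only on the data. Fix $\theta$ so that $C_*\theta^{b}\le\frac12\theta^\mu$.

For large $j$, the function $\ell'=\ell_j+\varepsilon_j\ell_\infty$ satisfies the second conclusion. The first holds because $u_j\to\lambda x_n$ uniformly in $Q_\theta$. So no sequence of counterexamples can have $\varepsilon_j\to0$. ∎

**Proposition 4.3.** *There are $\varepsilon_0,\alpha_2>0$ with the following property. If $u$ solves (2) in $Q_2$, $[g]\le\varepsilon_0^2$, and $|u-e\cdot x|\le\varepsilon_0$ in $Q_2$ for a unit vector $e$, then*
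$$E(u,r)\le Cr^{1+\alpha_2}\qquad\text{for }r\le1 .$$

*Proof.* By the intermediate value theorem, $u(y,0)=0$ for some $y$ parallel to $e$ with $d=|y|\le\varepsilon_0$. Put
$$\hat u(x,t)=u(x+y,t),\qquad\varepsilon=2\varepsilon_0,\qquad u_j(x,t)=\theta^{-j}\hat u(\theta^jx,\theta^{jp}t).$$
Since $2\mu\le\nu$, the coefficient in the equation for $u_j$ has seminorm at most $(\varepsilon\theta^{j\mu})^2$.

Start from $\ell_0=e\cdot x$ and apply Lemma 4.2 repeatedly. We obtain affine functions $\ell_j$ with
$$\sup_{Q_1}|u_j|\le3,\qquad\|u_j-\ell_j\|_1\le\varepsilon\theta^{j\mu},\qquad|D\ell_{j+1}-D\ell_j|\le C\varepsilon\theta^{j\mu}.$$
The third inequality follows from the second by the triangle inequality. It gives $|D\ell_j-e|\le C\varepsilon\le\frac12$ for small $\varepsilon_0$, so the iteration continues indefinitely.

By (H), $u_j-\ell_j$ is bounded in $C^{\alpha_0}(Q_{3/4})$. Interpolation with the $L^2$ bound gives
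$$\sup_{Q_{1/2}}|u_j-\ell_j|\le C(\varepsilon\theta^{j\mu})^\iota,\qquad\iota=\frac{2\alpha_0}{2\alpha_0+n+p}.$$
As $u_j(0,0)=0$, the same bound holds for $|\ell_j(0)|$. Put $\mu'=\iota\mu$. For each $r\le\frac12$ there is therefore a vector $\xi_r$ with
$$|\xi_r-e|\le C\varepsilon,\qquad\sup_{Q_r}|\hat u-\xi_r\cdot x|\le C\varepsilon^\iota r^{1+\mu'}.\tag{13}$$
In particular,
$$E(u,r)\le C(r+d)^{1+\mu'}\qquad(r\le1).\tag{14}$$
This settles the case $r\ge d$.

Let $r<d$. For small $\varepsilon_0$, (13) gives $|\hat u-e\cdot x|\le R/2$ on $\overline{Q_R}$ for all $R\le\frac12$. Hence $|u(0,0)|\ge d/2$, and $|u|\le3d$ in $Q_d$. Lemma 2.1, rescaled, yields
$$E(u,r)\le Cd^{-\alpha_1}r^{1+\alpha_1}.$$
By (14), we also have $E(u,r)\le Cd^{1+\mu'}$. Take the weighted geometric mean of these two bounds that eliminates $d$. This proves the claim with $\alpha_2=\alpha_1\mu'/(1+\mu'+\alpha_1)$. ∎

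## 5. The Liouville theorem and the interior estimate

**Proposition 5.1.** *Let $u$ solve (1) in $\mathbb R^n\times(-\infty,0]$. Suppose that $u(0,0)=0$ and $\sup_{Q_R}|u|=O(R)$ as $R\to\infty$. Then $u=\xi\cdot x$ for some $\xi\in\mathbb R^n$.*

*Proof.* Apply Theorem 4, rescaled to $Q_R$, and let $R\to\infty$. This shows that $L=\sup J_u$ is finite.

*The case $L=0$.* Now $u$ does not take both signs at any one time. Suppose $u\not\equiv0$. Replacing $u$ by $-u$ if necessary, we have $u(x_0,t_0)>0$ for some $t_0<0$. Let
$$t_1=\sup\{t\le0:\ u(x_0,\cdot)>0\text{ on }[t_0,t]\}>t_0 .$$
Then $u\ge0$ in $\mathbb R^n\times[t_0,t_1]$. Either $u(x_0,t_1)=0$, or $t_1=0$ and $u(0,t_1)=0$. Both contradict (P). So $u\equiv0$.

*The case $L>0$.* Multiply $u$ by a constant so that $L=1$. By Lemma 2.2, there are $R_j\to\infty$ such that
$$u_j(x,t)=R_j^{-1}u(R_jx,R_j^pt)$$
converges locally uniformly to a solution $U$. We have $J_{u_j}\le1$, $J_U\le1$ and $U(0,0)=0$.

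We claim that $J_U(\cdot,\cdot,t_0)$ attains the value $1$ for every $t_0<0$. Let $G$ be as in (5), and put $G_0=G(0,0,0)$, which is finite. The set
$$\mathcal K=\{(x,y):\ G(x,y,t_0)\le G_0+1\}$$
is compact and does not meet the diagonal.

If the claim fails, there is $\vartheta<1$ such that $J_{u_j}(\cdot,\cdot,t_0)\le\vartheta$ on $\mathcal K$ for all large $j$. Choose $\delta\in(0,\delta_0]$, independent of $j$, so small that $\vartheta e^{-\delta G(\cdot,\cdot,t_0)}\le e^{-\delta(G_0+1)}$ on $\mathcal K$. Then
$$J_{u_j}e^{-\delta G}\le e^{-\delta(G_0+1)}$$
holds at time $t_0$, both on and off $\mathcal K$. By Lemma 3.2, it holds for $t_0\le t<0$.

Fix $x\ne y$ and $t<0$, and evaluate this inequality at $(x/R_j,y/R_j,t/R_j^p)$. At these points $J_{u_j}$ equals $J_u(x,y,t)$, while $G\to G_0$. Thus $J_u(x,y,t)\le e^{-\delta}$. This contradicts $L=1$ and proves the claim.

By Lemma 3.3, each $U(\cdot,t)$ with $t<0$ is affine on both sides of its zero hyperplane. By the equation, $U_t=0$ wherever $U\ne0$. Since $U$ is continuous, it is independent of time. It is then $p$-harmonic, so the fluxes on the two sides of the hyperplane agree. This forces $\lambda=1$ in Lemma 3.3. Hence $U=e\cdot x$ for a unit vector $e$.

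Finally, fix $t_1\le0$. The functions $u_j(x,t+t_1R_j^{-p})$ converge to $e\cdot x$ uniformly on $Q_2$. Proposition 4.3 gives, for every $r>0$,
$$\inf_\ell\sup_{B_r}|u(\cdot,t_1)-\ell|\le CR_j^{-\alpha_2}r^{1+\alpha_2}\longrightarrow0 .$$
So $u$ is affine at each time. Then $\partial_t\beta(u)=0$, and the proposition follows. ∎

**Lemma 5.2.** *There is $\kappa\in(0,\frac12)$ with the following property. Let $u$ solve (2) in $Q_{1/\kappa}$, with*
$$[g]\le\kappa,\qquad\sup_{Q_1}|u|=1,\qquad\sup_{Q_R}|u|\le R^{1+\kappa}\quad(1\le R\le1/\kappa).$$
*Then either $|u(0,0)|\ge\kappa$, or $u$ satisfies the hypotheses of Proposition 4.3.*

*Proof.* Otherwise take counterexamples $u_j$ with $\kappa_j\to0$. By Lemma 2.2, a subsequence converges locally uniformly in $\mathbb R^n\times(-\infty,0]$ to a solution $U$ with a constant coefficient $g_\infty$. It satisfies $U(0,0)=0$, $\sup_{Q_1}|U|=1$, and $\sup_{Q_R}|U|\le R$ for $R\ge1$.

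The function $U(g_\infty^{1/2}x,t)$ solves (1). By Proposition 5.1, $U=e\cdot x$ for some vector $e$, and the normalization gives $|e|=1$. So $u_j$ satisfies the hypotheses of Proposition 4.3 for large $j$, a contradiction. ∎

**Proof of Theorem 1.** We may assume $|u|\le1$. Let $\bar\alpha=\min(\alpha_1,\alpha_2,\kappa)$. Choose $r_0\le\kappa$ with $\Lambda r_0^\nu\le\kappa$. Put $K=2r_0^{-1-\bar\alpha}$ and $M(r)=\sup_{Q_r}|u|$. We claim that
$$E(u,r)\le Cr^{1+\bar\alpha}\qquad(r\le1).\tag{15}$$
Since $E(u,r)\le M(r)$, this is clear if $M(r)<Kr^{1+\bar\alpha}$ for all $r\le1$.

Otherwise, let $r_*$ be the largest radius with $M(r_*)\ge Kr_*^{1+\bar\alpha}$. Then $r_*<r_0$, equality holds at $r_*$, and (15) holds for $r\ge r_*$. The function
$$\tilde u(x,t)=u(r_*x,r_*^pt)/M(r_*)$$
satisfies the hypotheses of Lemma 5.2. By Lemma 2.1 or Proposition 4.3, $E(\tilde u,r)\le Cr^{1+\bar\alpha}$ for $r\le1$. Scaling back proves (15) for $r\le r_*$.

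Apply (15) in the cylinder of radius $\frac14$ with vertex at each point of $Q_{3/4}$. Campanato's characterization of $C^{1,\bar\alpha}$ then bounds $\|u(\cdot,t)\|_{C^{1,\bar\alpha}(B_{2/3})}$ uniformly for $-2^{-p}<t\le0$.

For regularity in time, compare $Du$ with difference quotients of step $h<\frac16$ and use (H). In $Q_{1/2}$ this gives
$$|Du(x,t)-Du(x,t')|\le C\big(h^{\bar\alpha}+h^{-1}|t-t'|^{\alpha_0/p}\big).$$
Optimizing in $h$ proves the theorem with $\alpha=\alpha_0\bar\alpha/(1+\bar\alpha)$. ∎

**Proof of Theorem 3.** By Theorem 1 and scaling,
$$[Du]_{C^\alpha(Q_{R/2})}\le CR^{-1-\alpha}\sup_{Q_R}|u|\longrightarrow0 .$$
So $Du$ is constant, and then $\partial_t\beta(u)=0$. ∎

## 6. Weights and boundary regularity

The following corollary includes the weighted equation of [KSU] when the measure has a positive Hölder density.

**Corollary 6.1.** *Let $m=m(x)>0$ be of class $C^\nu$ on a closed ball. Weak solutions of*
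$$m\,\partial_t\beta(u)=\operatorname{div}\big(mA_g(Du)\big)\tag{16}$$
*are locally bounded and satisfy the interior estimate of Theorem 1, with constants that also depend on $m$ and the ball.*

*Proof.* By the theorem of Dacorogna and Moser [DM, Theorem 1], there is a $C^{1,\nu}$ diffeomorphism $\Xi$ of the closed ball with $\det D\Xi=cm$, where $c$ is a normalizing constant. Change variables by $\Xi$ in the weak formulation. Then (16) becomes (2), with the $C^\nu$ coefficient $(D\Xi\,g\,D\Xi^T)\circ\Xi^{-1}$. ∎

**Proof of Theorem 2.** By Theorem 1 and a covering argument, it suffices to work near a boundary point. There $\Omega=\{x_n>\psi(x')\}$ with $\psi\in C^{1,\nu}$.

Let $\mathbf n=(-D\psi,1)$, and let $\eta$ be a smooth mollifier on $\mathbb R^{n-1}$. Define
$$\Theta(y)=(y',\psi(y'))+y_n\int\mathbf n(y'-y_nz)\,\eta(z)\,dz .$$
The first derivatives of the last term are integrals of $\mathbf n(y'-y_nz)$ against the kernels $\partial_i\eta$ and $\eta-\operatorname{div}(z\eta)$. Hence $\Theta\in C^{1,\nu}$ and $\partial_n\Theta(y',0)=\mathbf n(y')$. So $\Theta$ is a local $C^{1,\nu}$ diffeomorphism that takes $\{y_n>0\}$ to $\Omega$.

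In a half-ball, $\tilde u(y,t)=u(\Theta(y),t)$ solves (16) with
$$m=|\det D\Theta|,\qquad g=(D\Theta^TD\Theta)^{-1}.$$
Since $\mathbf n$ is normal to $\partial\Omega$, we have $g_{in}=0$ on $\{y_n=0\}$ for $i<n$. Let $R$ be the reflection in this hyperplane. The extensions $m(Ry)=m(y)$ and $g(Ry)=Rg(y)R$ are therefore $C^\nu$ in the full ball.

Extend $\tilde u$ oddly in the Dirichlet case and evenly in the Neumann case. The extension lies in the energy class. Its weak formulation with test function $\varphi$ is the half-ball formulation with test function $\varphi(y,t)-\varphi(Ry,t)$ in the Dirichlet case, and $\varphi(y,t)+\varphi(Ry,t)$ in the Neumann case. Each is admissible.

So the extension solves (16) in the full ball. Apply Corollary 6.1 and transform back by $\Theta$. ∎
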